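\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\quot}{/\!\!/}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An explicit rigid triple in every simple algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

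\begin{abstract}
  In every simple algebraic group of rank $r$, in any characteristic
  other than $2$, we write down an $r$-parameter family of rigid triples
  as products of Chevalley generators. We deduce that $\Aut(\Ee_8(p^k))$
  is a Galois group over $\Qq$ for infinitely many $k$, and we exhibit a
  thin monodromy group of type $\Ee_7$.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to give a closed formula, valid in every Lie type, for a family
of rigid triples. A triple $(x,y,z)$ with $xyz=1$ in a group is
\emph{rigid} if the conjugacy classes of $x$, $y$ and $z$ determine it up
to simultaneous conjugation. Such triples are the main tool for realizing
groups of Lie type as Galois groups, and a basic source of monodromy
groups.

For $GL(n)$, Levelt's normal form gives rigid triples as explicit matrices
with free eigenvalues (see~\cite{bh}), and Belyi~\cite{belyi} treated the
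classical groups by linear algebra. For the exceptional groups, the usual
method is to count solutions with Deligne--Lusztig characters, as in the
work of Malle~\cite{malle}. Yun~\cite{yun} constructed motivic local
systems of types $\Ee_7$ and $\Ee_8$, among others, and conjectured that
their monodromy triples are rigid. This was proved for $\Ee_8$ by
Guralnick and Malle~\cite{gm} (see also Lusztig~\cite{lusztig2}), and for
$\mathbf{F}_4$ by Guralnick, L\"ubeck and Yu~\cite{gly}. A count does not
produce the triple, so it says little about the group of integral matrices
which the triple generates.

Let $\G$ be a simple Chevalley group of adjoint type, with maximal torus
$\T$, Weyl group $W$, rank $r$ and $N$ positive roots. For a simple root
$\alpha$, let $\varphi_\alpha\colon SL(2)\to\G$ be the usual homomorphism
over $\Zz$, and put
$$
\dot s_\alpha=\varphi_\alpha\begin{pmatrix}0&-1\\1&0\end{pmatrix},
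\qquad
u_\alpha=\varphi_\alpha\begin{pmatrix}0&-1\\1&2\end{pmatrix}.
$$
Let $w_0=s_{\alpha(1)}\cdots s_{\alpha(N)}$ be a reduced expression of the
longest element of $W$. Let $\delta$ be the graph automorphism attached to
$-w_0$; it is trivial if $-1\in W$, for instance for $\Ee_7$ and $\Ee_8$.
In $\G\rtimes\langle\delta\rangle$, define
\begin{equation}\label{eq-def}
\theta=\delta\,\dot s_{\alpha(1)}\cdots\dot s_{\alpha(N)},
\qquad
v=\delta\,u_{\alpha(1)}\cdots u_{\alpha(N)},
\qquad
v_s=s^{-1}vs\quad(s\in\T).
\end{equation}
The element $\theta$ is the Chevalley involution. We call $t\in\T$
\emph{non-resonant} if $\alpha(t)\neq-1$ for every root $\alpha$.

\begin{theorem}\label{th-1}
  Suppose the base field is algebraically closed, of characteristic
  different from $2$. Let $t\in\T$ be non-resonant, and let $s\in\T$
  satisfy $s^2=t$.
  \par
  \emph{(1)} The product $\theta v_s$ is a regular element of $\G$, with
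  semisimple part conjugate to $t$. The pair $(\theta,v_s)$ has finite
  centralizer and normalizes no proper parabolic subgroup.
  \par
  \emph{(2)} If $x$ is conjugate to $\theta$, $y$ is conjugate to $v$, and
  the semisimple part of $xy$ is conjugate to $t$, then the pair $(x,y)$
  is conjugate to $(\theta,v_s)$.
\end{theorem}

So the triple $(\theta,v_s,(\theta v_s)^{-1})$ is rigid. For $\Ee_8$ we
have $v=(u_{\alpha_1}\cdots u_{\alpha_8})^{15}$, with the simple roots in
bipartite order, and the single value $t=1$ gives the triple of Yun and
Guralnick--Malle.

We give two applications. The first uses the freedom in the choice of $t$.

\begin{theorem}\label{th-2}
  There is an absolute constant $m_0$ with the following property. Let
  $m\geq m_0$, let $p\nmid m$ be an odd prime which generates
  $(\Zz/m\Zz)^\times/\{\pm1\}$, and let $k$ be the order of this group.
  Then $\Aut(\Ee_8(p^k))=\Ee_8(p^k)\rtimes\Zz/k\Zz$ is the Galois group of
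  infinitely many extensions of $\Qq$.
\end{theorem}

For example, if $p\equiv\pm3\pmod 8$, we may take for $k$ any large enough
power of $2$.

The second application uses the formula itself. A subgroup of $\G(\Zz)$ is
\emph{thin} if it is Zariski-dense and of infinite index. The problem of
deciding which monodromy groups are thin was put forward by
Sarnak~\cite{sarnak}. Thin examples in classical groups were found by Brav
and Thomas~\cite{bt} and by Fuchs, Meiri and Sarnak~\cite{fms}, both
starting from Levelt's matrices. We know of no earlier example of type
$\Ee_7$.

\begin{theorem}\label{th-3}
  Let $\G$ be of type $\Ee_7$. The subgroup of $\G(\Zz)$ generated by
  $\theta$ and $v$ is the free product $\Zz/2\Zz*\Zz$. It is thin, and it
  is the monodromy group of a local system of geometric origin on
  $\Pp^1-\{0,1,\infty\}$.
\end{theorem}

Behind Theorem~\ref{th-1} is the principle used by Jouve, Kowalski and
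Zywina in~\cite{jkz}, and established in general in~\cite{jkz2}: the
eigenvalues of a typical element of $\G$ have Galois group $W$. We apply
it to the product of two conjugacy classes. A typical product $xy$ lies in
$|W|$ Borel subgroups. If one of them is opposite to its image under $x$,
a dimension count puts $(x,y)$ in the form $(\theta,v_s)$. If the Galois
group is all of $W$, the other Borel subgroups have this property too, so
the normal form depends only on the conjugacy class of $xy$. This is
rigidity. The Galois group is controlled one reflection at a time, by a
computation in $PGL(2)$, and no character theory is needed.

\begin{remark}
  Two natural questions are not settled here. Theorem~\ref{th-2} does not
  realize the simple group $\Ee_8(p^k)$ itself over $\Qq$: its fixed field
  is the real cyclotomic field of degree $k$. Also, we do not know whether
  Theorem~\ref{th-3} holds for $\Ee_8$, because our proof needs a
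  minuscule representation.
\end{remark}

\textbf{Notation.} We write $\B=\T\U$ for the standard Borel subgroup,
$\mathfrak g$ for the Lie algebra, and $x_\beta(c)$ for the root elements.
Conjugation is always by elements of $\G$, and $Z(x)$ is the centralizer
of $x$ in $\G$. For a subgroup $B$, we put ${}^xB=xBx^{-1}$. The transpose
of a matrix $M$ is $M^\top$.

\section{A priori bound on the number of triples}\label{sec-bound}

In this section the base field is algebraically closed, of characteristic
different from $2$. For every simple root $\alpha$ we have
\begin{equation}\label{eq-theta}
\theta\varphi_\alpha(M)\theta^{-1}=\varphi_\alpha((M^\top)^{-1}).
\end{equation}
Indeed, $\dot s_\alpha$ acts in this way, and the standard lift of
$w_0s_\alpha$ carries $\varphi_\alpha$ to $\varphi_{\delta\alpha}$
(see~\cite[9.3.5]{springer}). Hence $\theta^2=1$, the element $\theta$
inverts $\T$, and ${}^\theta\B$ is opposite to $\B$. Counting fixed
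vectors in $\mathfrak g$ gives $\dim Z(\theta)=N$.

We use only two properties of $v$, both checked in
Section~\ref{sec-construction}:
\begin{itemize}
\item[(a)] $v=\theta n$, where $n\in\U$ has coordinate $\pm2$ at every
  simple root;
\item[(b)] $\dim Z(v)\geq N$.
\end{itemize}
By (a), we have
\begin{equation}\label{eq-g}
\theta v_s=sns\in s^2\U.
\end{equation}

\begin{proposition}\label{pr-bound}
  The conclusions of Theorem~\ref{th-1} hold for any $v$ satisfying
  \emph{(a)} and \emph{(b)}. Moreover $\dim Z(v)=N$.
\end{proposition}

For $x\in\theta\G$, call a Borel subgroup $B$ \emph{generic for $x$} if
${}^xB$ is opposite to $B$. Thus $\B$ is generic for $\theta$ and for $v$.
If $g\in B$, we conjugate $B$ to $\B$ and take the component in $\T$ of
the image of $g$. The result does not depend on the conjugating element,
and we call it the \emph{parameter of $g$ at $B$}.

The first lemma is an easy instance of the homogeneity found by
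Lusztig~\cite{lusztig1} and He--Lusztig~\cite{hl} for Bruhat cells of
elliptic elements of $W$.

\begin{lemma}\label{lm-transitive}
  Let $x\in\theta\G$ have a generic Borel subgroup, and assume
  $\dim Z(x)\geq N$. Then $\dim Z(x)=N$, and $Z(x)$ acts transitively,
  with finite stabilizers, on the Borel subgroups which are generic for
  $x$.
\end{lemma}

\begin{proof}
  Let $B$ be generic for $x$. After conjugation, $B=\B$ and
  ${}^x\B={}^\theta\B$, so that $x=\theta b$ with $b\in\B$. An element
  $z\in Z(x)\cap\B$ lies in $\B\cap{}^x\B=\T$, and satisfies
  $bzb^{-1}=\theta z\theta=z^{-1}$. Reducing modulo $\U$ gives $z^2=1$.

  So the stabilizers are finite, and each orbit of generic Borel subgroups
  has dimension $\dim Z(x)\geq N$. The flag variety is irreducible of
  dimension $N$. Hence these orbits are open, and there is only one.
\end{proof}

\begin{lemma}\label{lm-normal}
  Let $x$ be conjugate to $\theta$ and $y$ to $v$. Let $B$ be a Borel
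  subgroup containing $xy$ which is generic for $x$. Then $(x,y,B)$ is
  conjugate to $(\theta,v_s,\B)$, where $s$ is any square root in $\T$ of
  the parameter of $xy$ at $B$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lm-transitive} for $\theta$, we may assume $x=\theta$ and
  $B=\B$. Since $\theta y\in\B$, we have ${}^y\B={}^\theta\B$, so $\B$ is
  generic for $y$. By Lemma~\ref{lm-transitive} for $v$, there is $b\in\B$
  with $y=b^{-1}vb$. As ${}^y\B={}^v\B={}^\theta\B$, the element $b$
  normalizes ${}^\theta\B$, and therefore $b\in\T$.

  Thus $y=v_b$, and the parameter is $b^2$ by~\eqref{eq-g}. Any other
  square root differs from $b$ by an element of the $2$-torsion subgroup
  $\T[2]$, and this subgroup commutes with $\theta$.
\end{proof}

The next lemma is where the number $2$ in (a) is used. Let
$\mathbf P_\alpha\supset\B$ be the minimal parabolic subgroup attached to
a simple root $\alpha$.

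\begin{lemma}\label{lm-wall}
  Let $t=s^2$, and assume $\alpha(t)\neq-1$. If $\alpha(t)=1$, then $\B$
  is the only Borel subgroup of $\mathbf P_\alpha$ containing
  $\theta v_s$. Otherwise there is exactly one other. It is generic for
  $\theta$, and the parameter of $\theta v_s$ there is $s_\alpha(t)$.
\end{lemma}

\begin{proof}
  The parabolic subgroups $\mathbf P_\alpha$ and
  ${}^\theta\mathbf P_\alpha$ are opposite; let $\mathbf L$ be their
  common Levi subgroup. The Borel subgroups of either one correspond to
  those of $\mathbf L$, which form a projective line. A Borel subgroup of
  the first is opposite to a Borel subgroup of the second exactly when the
  two points of this line are distinct.

  Take the coordinate $z$ given by $\varphi_\alpha$, so that $\B$ is the
  point $\infty$. By~\eqref{eq-theta}, $\theta$ acts as $z\mapsto-1/z$.
  Hence the point $z$ is generic for $\theta$ unless $z^2+1=0$.

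  Put $a=\alpha(s)$. By (a) and~\eqref{eq-g}, the element $\theta v_s$
  acts as $z\mapsto a^2z\pm2a$. If $a^2=1$, its only fixed point is
  $\infty$. Otherwise it also fixes $z_0=\pm2a/(1-a^2)$, and
  $$
  z_0^2+1=\Bigl(\frac{1+a^2}{1-a^2}\Bigr)^2\neq0,
  $$
  since $a^2=\alpha(t)\neq-1$. Finally, the image of $\theta v_s$ in
  $\mathbf L$ is $x_\alpha(z_0)\,t\,x_\alpha(z_0)^{-1}$, and the new Borel
  subgroup is the conjugate of $\B$ by $x_\alpha(z_0)\dot s_\alpha$. This
  gives the parameter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-bound}]
  The equality $\dim Z(v)=N$ is part of Lemma~\ref{lm-transitive}. Let
  $t=s^2$ be non-resonant, and put $g=\theta v_s$. Every element of the
  orbit $Wt$ is also non-resonant.

  Let $B$ be a Borel subgroup containing $g$. A minimal gallery of given
  type from $\B$ to $B$ is unique, so $g$ fixes each of its members.
  Applying Lemmas~\ref{lm-normal} and~\ref{lm-wall} at each step, we see
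  that $B$ is generic for $\theta$, with parameter in $Wt$. At each step
  there is at most one choice of a given type. So $g$ lies in finitely
  many Borel subgroups, which means that $g$ is
  regular~\cite[Th.~1.1]{steinberg}.

  The centralizer of $(\theta,v_s)$ permutes these finitely many Borel
  subgroups, and $Z(\theta)\cap\B$ is finite. Hence the centralizer is
  finite. If a parabolic subgroup $P$ is normalized by $\theta$ and $v_s$,
  then $g\in P$, so $P$ contains a Borel subgroup $B$ with $g\in B$. It
  then contains the opposite Borel subgroup ${}^\theta B$, and $P=\G$.
  This proves (1).

  The same two lemmas, together with the fact that $s_\alpha(t)=t$ when
  $\alpha(t)=1$, show that for non-resonant $s^2$,
  \begin{equation}\label{eq-inv}
  (\theta,v_s)\text{ is conjugate to }(\theta,v_{s'})
  \quad\text{whenever } s'^2\in Ws^2.
  \end{equation}

  For (2), let $Y$ be the product of the closures of the classes of
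  $\theta$ and $v$. It is an irreducible affine variety of dimension
  $2(\dim\G-N)=\dim\G+r$. Taking the semisimple class of the product
  defines a morphism $\pi\colon Y\quot\G\to\T/W$.

  By (1), the map $\G\times\T\to Y$ which sends $(h,s)$ to
  $h(\theta,v_s)h^{-1}$ has finite fibers on the open set where $s^2$ is
  non-resonant. It is therefore dominant, and so is the map
  $\T\to Y\quot\G$ given by $s\mapsto(\theta,v_s)$. By~\eqref{eq-inv}, the
  latter map is invariant under $\T[2]\rtimes W$ on a dense set, and hence
  everywhere. Squaring identifies the quotient of $\T$ by this finite
  group with $\T/W$. We obtain a dominant morphism
  $$
  j\colon\T/W\longrightarrow Y\quot\G
  $$
  with $\pi\circ j=\mathrm{id}$. A section of a separated morphism has
  closed image, so $j$ is surjective and $\pi$ is bijective. It follows
  that each fiber of $Y\to\T/W$ contains a single closed orbit, which lies
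  in the closure of every orbit in that fiber.

  For non-resonant $t$, the orbit of $(\theta,v_s)$ is closed. Otherwise,
  by the Hilbert--Mumford criterion~\cite{kempf}, the pair would have a
  limit under some non-trivial cocharacter, and would normalize the
  corresponding proper parabolic subgroup (see~\cite[\S 6]{bmr} for
  disconnected groups). This orbit has dimension $\dim\G$, so it cannot
  lie in the closure of another orbit. It is therefore the whole fiber,
  which proves (2).
\end{proof}

\begin{remark}
  Over the non-resonant regular semisimple classes, the fiber product
  $Y\times_{\T/W}\T$ is the image of an open subset of $\G\times\T$, so it
  is irreducible. Equivalently, over the function field of $Y$, the
  characteristic polynomial of $\Ad(xy)$ has Galois group $W$. This is the
  form which the principle of~\cite{jkz} takes here.
\end{remark}

\section{Construction of the triple}\label{sec-construction}

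We now check (a) and (b) for the element $v$ of~\eqref{eq-def}. This will
finish the proof of Theorem~\ref{th-1}.

We have $u_\alpha=\dot s_\alpha x_\alpha(2)$. Moving all the factors
$\dot s_\alpha$ to the left gives $v=\theta n$, with
$$
n=x_{\beta_1}(\pm2)\cdots x_{\beta_N}(\pm2),\qquad
\beta_i=s_{\alpha(N)}\cdots s_{\alpha(i+1)}(\alpha(i)).
$$
Each positive root occurs exactly once among the $\beta_i$. This proves
(a).

\begin{lemma}\label{lm-braid}
  The elements $u_\alpha$ satisfy the braid relations of $W$. The same
  holds for their analogues in the simply connected cover of $\G$.
\end{lemma}

\begin{proof}
  Suppose first that $\G$ is simply laced. Orthogonal simple roots give
  commuting elements. For adjacent ones we compute in $SL(3)$, where
  $$
  u_1=\begin{pmatrix}0&-1&0\\1&2&0\\0&0&1\end{pmatrix},\quad
  u_2=\begin{pmatrix}1&0&0\\0&0&-1\\0&1&2\end{pmatrix},\quad
  u_1u_2u_1=u_2u_1u_2=\begin{pmatrix}0&0&1\\0&-1&-2\\1&2&2\end{pmatrix}.
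  $$
  By Matsumoto's theorem, the product of the $u_\alpha$ along a reduced
  word then depends only on the element of $W$ which the word represents.

  The other types arise by folding the diagrams $A_{2n-1}$, $D_{n+1}$,
  $E_6$ and $D_4$. Each $\varphi_\alpha$ is then a product of the
  commuting homomorphisms $\varphi_{\alpha'}$, with $\alpha'$ running over
  an orbit of orthogonal simple roots. Reduced words unfold to reduced
  words, so the relations follow from the simply laced case.
\end{proof}

Hence $\Delta=u_{\alpha(1)}\cdots u_{\alpha(N)}$ does not depend on the
reduced expression. It is the image of the Garside element of the Artin
group, so that $\Delta u_\alpha\Delta^{-1}=u_{\delta\alpha}$
(see~\cite{bs}). Consequently
\begin{equation}\label{eq-commute}
v=\delta\Delta\quad\text{commutes with every } u_\alpha .
\end{equation}

In characteristic $0$, the element $u_\alpha$ is unipotent, with logarithm
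$$
X_\alpha=d\varphi_\alpha\begin{pmatrix}-1&-1\\1&1\end{pmatrix}
=f_\alpha-h_\alpha-e_\alpha .
$$
So the Lie algebra of $Z(v)$ contains all the $X_\alpha$. Grade
$\mathfrak g$ by the height of roots. An iterated bracket of the
$X_\alpha$ equals the same bracket of the $f_\alpha$, plus terms of larger
degree. The $f_\alpha$ generate a Lie algebra of dimension $N$, and
therefore $\dim Z(v)\geq N$.

The element $v$ is defined over $\Zz$, and the dimension of its
centralizer cannot decrease under reduction modulo $p$. This proves (b) in
every characteristic.

\begin{remark}
  In type $A$, the $u_\alpha$ give the Burau representation with parameter
  $-1$. The elements $\dot s_\alpha$ satisfy the braid relations by a
  theorem of Tits, and Lemma~\ref{lm-braid} says that the lower right
  entry may be changed from $0$ to $2$.
\end{remark}

\section{Infinitely many extensions}\label{sec-galois}

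To prove Theorem~\ref{th-2}, we need to know which group the triple
generates. For most $t$ the following criterion is enough.

\begin{proposition}\label{pr-adjoint}
  Let $t=s^2$, and assume that the values of the roots at $t$ are distinct
  and different from $\pm1$. Then every subspace of $\mathfrak g$ stable
  under $\theta$ and $v_s$ is stable under $\G$.
\end{proposition}

\begin{proof}
  Let $V$ be such a subspace, and put $g=\theta v_s$. Let $\Psi$ be the
  set of roots $\alpha$ for which $\alpha(t)$ is an eigenvalue of $g$ on
  $V$, and let $\chi$ be their sum.

  Let $\mu$ be a dominant regular cocharacter. It defines a $\B$-stable
  filtration $(\mathfrak g_{\geq i})$, and $g$ acts on the graded pieces
  as $t$ does. So the graded space of $V$ is the sum of the root spaces
  for $\Psi$ and of a subspace of degree $0$.

  Decompose a generator of the line $\bigwedge^{\dim V}V$ into weight
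  vectors for $\mu$. By what we just said, the lowest weight which occurs
  is $\langle\chi,\mu\rangle$. Since $\theta$ preserves $V$ and inverts
  $\mu$, the highest is $-\langle\chi,\mu\rangle$. Hence
  $\langle\chi,\mu\rangle\leq0$, with equality only if $V$ is stable under
  $\mu$.

  By~\eqref{eq-inv}, we may repeat the argument with $wt$ in place of $t$,
  which replaces $\chi$ by $w\chi$. So $\langle w\chi,\mu\rangle\leq0$ for
  all $w\in W$. These numbers add up to $0$, so they all vanish. As $\mu$
  was arbitrary, $V$ is stable under $\T$.

  By~\eqref{eq-g}, it is then stable under $n$. The stabilizer of $V$ in
  $\U$ is closed and normalized by $\T$, so it is a product of root
  subgroups~\cite[14.4]{borel}. By (a), it contains all the simple root
  subgroups. These and their images under $\theta$ generate $\G$.
\end{proof}

We also use the theorem of Larsen and Pink~\cite[Th.~0.5]{lp}. For
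$\G=\Ee_8$, it provides a representation $R$ of $\G$ over $\Zz$ with the
following property. If $\Gamma\subset\G(\overline{\Ff}_p)$ is finite, and
every $\Gamma$-stable subspace of $R\otimes\overline{\Ff}_p$ is
$\G$-stable, then $\Gamma$ is the group of fixed points of a Frobenius
map, and so is conjugate to $\G(\Ff_{q'})$ for some power $q'$ of $p$.

The stabilizers of subspaces of $R$ form a family of finite type over
$\Zz$, so those which are finite have order at most some constant $C$.
Suppose that $\Gamma$ is irreducible on $\mathfrak g$. Then any proper
closed subgroup containing $\Gamma$ has trivial Lie algebra, and is
finite. So the conclusion above holds as soon as $|\Gamma|>C$.

\begin{proof}[Proof of Theorem~\ref{th-2}]
  Let $\G=\Ee_8$ over $\overline{\Ff}_p$, and $q=p^k$. Fix once and for
  all a primitive cocharacter $\lambda$ which takes distinct non-zero
  values on the roots. Let $\zeta\in\overline{\Ff}_p^\times$ have order
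  $m$, and put $t=\lambda(\zeta)$, an element of order $m$.

  If $m$ is large, then $t$ satisfies the hypothesis of
  Proposition~\ref{pr-adjoint}, and moreover
  \begin{equation}\label{eq-stab}
  t^a\in Wt\quad\text{if and only if}\quad a\equiv\pm1\pmod m .
  \end{equation}
  Indeed, $a\lambda\equiv w\lambda\pmod m$ implies
  $\lambda\wedge w\lambda\equiv0\pmod m$. For large $m$ this forces
  $w\lambda=\pm\lambda$, and so $a\equiv\pm1$. The converse holds because
  $-1\in W$.

  We first determine $\Gamma=\langle\theta,v_s\rangle$, where $s^2=t$. Let
  $F$ be the standard Frobenius map over $\Ff_p$. It preserves the classes
  of $\theta$ and $v$, and sends $t$ to $t^p$. Since
  $q\equiv\pm1\pmod m$, Theorem~\ref{th-1} shows that the orbit of
  $(\theta,v_s)$ is stable under $F^k$. By Lang's theorem, it contains a
  pair $(x,y)$ in $\G(\Ff_q)$, and we may take
  $\Gamma=\langle x,y\rangle$.

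  The adjoint module of $\Ee_8$ is irreducible in every characteristic, so
  $\Gamma$ is irreducible on it by Proposition~\ref{pr-adjoint}. If $m>C$,
  it follows that $\Gamma$ is conjugate to some $\G(\Ff_{q'})$, with
  $q'\leq q$. This group contains a conjugate of $t$, so $t^{q'}\in Wt$.
  By~\eqref{eq-stab}, $q'$ is a power of $q$. Hence $\Gamma=\G(\Ff_q)$.

  The rest is the classical descent argument
  (see~\cite[Ch.~7--8]{serre}). Let $\Pi$ be the fundamental group of
  $\Pp^1_{\Qq}-\{0,1,\infty\}$, and let $\overline\Pi\subset\Pi$ be the
  geometric fundamental group, with its standard generators satisfying
  $\gamma_0\gamma_1\gamma_\infty=1$. Define a surjection
  $\rho\colon\overline\Pi\to\Gamma$ by $\rho(\gamma_0)=x$ and
  $\rho(\gamma_1)=y$.

  Let $\sigma\in\Pi$ have cyclotomic character $a\in\widehat{\Zz}^\times$,
  and put $\rho'(\gamma)=\rho(\sigma\gamma\sigma^{-1})$. The elements
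  $\rho'(\gamma_0)$, $\rho'(\gamma_1)$ and their product are conjugate to
  $x^a=x$, to $y^a$ and to $(xy)^a$. The element $y$ is unipotent by
  Appendix~A, so $y^a$ is conjugate to $y$ in $\G$
  (see~\cite[Cor.~3]{ls}).

  Choose $i$ with $a\equiv\pm p^i\pmod m$. By Theorem~\ref{th-1}, the
  homomorphism $\rho'$ is conjugate to $F^i\circ\rho$ by some $h\in\G$.
  This element normalizes $\G(\Ff_q)$, and hence belongs to it. Therefore
  $\ker\rho$ is normal in $\Pi$, and $\sigma$ acts on
  $\overline\Pi/\ker\rho\simeq\Gamma$ as $F^i$ times an inner
  automorphism.

  The resulting homomorphism $\Pi\to\Aut(\Gamma)$ is surjective, because
  $\overline\Pi$ gives the inner automorphisms and $i$ takes every value
  modulo $k$. So $\Aut(\Gamma)$ is the Galois group of an extension of
  $\Qq(T)$, with field of constants $\Qq(\cos(2\pi/m))$. Hilbert's
  irreducibility theorem gives infinitely many distinct specializations
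  with the same group.
\end{proof}

\section{A thin monodromy group}\label{sec-thin}

In this section $\G$ is of type $\Ee_7$ over $\Cc$. We lift $\theta$, $v$,
$n$ and the $u_\alpha$ to the simply connected group by the same formulas,
and let them act on the representation of dimension $56$. The
relation~\eqref{eq-commute} still holds.

This representation has a basis of weight vectors $(b_\lambda)$ such that,
for every simple root $\alpha$, we have
$e_\alpha b_\lambda=b_{\lambda+\alpha}$ and
$f_\alpha b_\lambda=b_{\lambda-\alpha}$, where $b_\mu=0$ if $\mu$ is not a
weight (see~\cite{geck}). In this basis,
\begin{equation}\label{eq-56}
\theta b_\lambda=\pm b_{-\lambda},\qquad\theta^2=-1,\qquad
\theta g\theta^{-1}=(g^\top)^{-1}
\end{equation}
for every $g$ in the group.

Normalize the roots to have squared length $2$. For weights $\lambda$ and
$\mu$, put
$$
d(\lambda,\mu)=\tfrac12|\lambda-\mu|^2=\tfrac32-(\lambda,\mu)
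\in\{0,1,2,3\}.
$$
Then $d(-\lambda,\mu)=3-d(\lambda,\mu)$, and $d(\lambda,\mu)=1$ exactly
when $\lambda-\mu$ is a root. Adding a root to $\mu$ changes
$d(\lambda,\mu)$ by at most $1$. So for $X\in\mathfrak g$,
\begin{equation}\label{eq-dist}
(X^i)_{\lambda\mu}=0\quad\text{if } i<d(\lambda,\mu).
\end{equation}

As in~\cite{bt}, freeness will come from an invariant cone. Here the cone
is simply the positive orthant.

\begin{proposition}\label{pr-entries}
  Every entry of the matrix $M(k)=\theta^{-1}v^k$, as a function of
  $k\in\Zz$, is a product of three factors taken from $k-1$, $k$ and
  $k+1$. The diagonal entries equal $k^3$.
\end{proposition}

\begin{proof}
  By Appendix~A, we have $v=\exp X$, where $X^4=0$ and $X^3$ has rank one.
  So the entries of $M(k)$ are polynomials of degree at most $3$, and
  $M(k)_{\lambda\mu}=\pm(v^k)_{-\lambda,\mu}$.

  \emph{Step 1: the entries are monic.} The row space of $X^3$ is a line,
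  stable under the unipotent elements $u_\alpha$ by~\eqref{eq-commute},
  and hence fixed by them. A row vector fixed by $u_\alpha$ has equal
  coordinates at $\mu$ and $\mu-\alpha$. So each row of $X^3$ is constant,
  and the same holds for the coefficient of $k^3$ in $M(k)$.

  By~\eqref{eq-dist}, the entry $M(k)_{\lambda\mu}$ is divisible by
  $k^{3-d(\lambda,\mu)}$. In particular the diagonal entries are multiples
  of $k^3$. They equal $1$ at $k=1$, because $M(1)=n$. Hence the diagonal
  entries are $k^3$, and every entry is monic of degree $3$.

  \emph{Step 2: each entry off the diagonal vanishes at $1$ or at $-1$.}
  By~\eqref{eq-56},
  $$
  M(1)=n,\qquad M(-1)=\theta^{-1}n^{-1}\theta^{-1}=-n^\top .
  $$
  Since $n$ is triangular, the claim follows. When $d(\lambda,\mu)=1$, it
  shows that the entry is $k^2(k\pm1)$.

  \emph{Step 3: the case $d(\lambda,\mu)=2$.} Let $\eps$ be a diagonal
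  matrix of signs $\eps(\lambda)$ which change whenever a simple root is
  added to $\lambda$. Then $u_\alpha^\top=\eps u_\alpha\eps$. The reverse
  of a reduced word for $w_0$ is again one, so $v^\top=\eps v\eps$. Thus
  \begin{equation}\label{eq-sym}
  X_{\mu\lambda}=\eps(\lambda)\eps(\mu)X_{\lambda\mu}.
  \end{equation}

  Let $c_\beta$ be the coefficient of $X$ at the root $\beta$ in a
  Chevalley basis, so that $X_{\mu+\beta,\mu}=\pm c_\beta$. Let $\alpha$
  be simple, and let $\beta$ be a positive root with $(\beta,\alpha)=-1$.
  The root spaces for $\beta$ and $\beta+\alpha$ form a copy of the
  standard representation of $\varphi_\alpha(SL(2))$. The component of $X$
  in it is fixed by $u_\alpha$, so $c_{\beta+\alpha}=\pm c_\beta$. Such
  steps connect all the positive roots. With~\eqref{eq-sym}, we see that
  all the $c_\beta$ have the same absolute value $c$.

  Hence, for $d(\lambda,\mu)=2$, the entry $M(k)_{\lambda\mu}$ has the
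  form $k(k^2+bk\pm c)$. To find $c$, use Bourbaki's numbering and take
  $$
  \lambda=\nu-\alpha_2,\qquad\mu=\nu-\alpha_3,\qquad
  \nu=\omega_7-\alpha_7-\alpha_6-\alpha_5-\alpha_4 .
  $$
  These weights have the same height, and $d(\lambda,\mu)=2$. So
  $n_{\lambda\mu}=n_{\mu\lambda}=0$, the entry is $k^3-k$, and $c=1$. By
  Step~2, every entry with $d(\lambda,\mu)=2$ is now $k(k\pm1)^2$ or
  $k(k^2-1)$.

  \emph{Step 4: the case $d(\lambda,\mu)=3$.} Here $\lambda=-\mu$, and
  $M(k)_{\lambda\mu}=\eta\,(v^k)_{\mu\mu}$ for some sign $\eta$. Put
  $h=X_{\mu\mu}$. By~\eqref{eq-sym} and Step~3,
  $$
  (X^2)_{\mu\mu}=h^2+\sum_{d(\mu,\nu)=1}\eps(\mu)\eps(\nu).
  $$
  The sum has $27$ terms. The roots of even height form a subsystem of
  type $A_7$, under which our representation is the sum of
  $\bigwedge^2\Cc^8$ and its dual. A weight of $\bigwedge^2\Cc^8$ differs
  by a root from exactly $12$ others. So the sum is $12-15=-3$, and by
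  Step~1,
  $$
  (v^k)_{\mu\mu}=1+hk+\frac{h^2-3}{2}\,k^2+\eta k^3 .
  $$
  By Step~2, we have $\frac12(h+\eta)(h-\eta)=\pm(h+\eta)$, so that
  $h=3\eta$ or $h=-\eta$. The entry of $M(k)$ is $(k+\eta)^3$ in the first
  case, and $(k^2-1)(k-\eta)$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-3}]
  For $k\neq0$, put $P(k)=\operatorname{sign}(k)M(k)$. By
  Proposition~\ref{pr-entries}, this matrix has non-negative entries, and
  its diagonal entries are at least $1$. It is not diagonal: we have
  $P(1)=n$ and $P(-1)=n^\top$, and all entries are positive when
  $|k|\geq2$. A product $P(k_1)\cdots P(k_l)$ is entrywise at least
  $P(k_1)$, so it is not diagonal either.

  Every non-trivial element of $\Zz/2\Zz*\Zz$ is conjugate to one whose
  image in $\G$ is $\theta$, or $v^k$, or
  $\theta v^{k_1}\cdots\theta v^{k_l}$, with $l\geq1$ and non-zero
  exponents. We have just seen that the last kind is non-trivial, and the
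  first two kinds clearly are. So $\Gamma=\langle\theta,v\rangle$ is the
  free product. In particular it contains no copy of $\Zz^2$, and so has
  infinite index in $\G(\Zz)$.

  Let $H$ be the identity component of the Zariski closure of $\Gamma$. By
  Theorem~\ref{th-1} with $s=1$ and the Borel--Tits theorem, $H$ is
  reductive. It contains the regular unipotent element $n=\theta v$. The
  only proper connected reductive subgroups of $\Ee_7$ containing such an
  element are the principal subgroups of type $A_1$
  (see~\cite[Th.~1.4]{tz}), and all their non-trivial unipotent elements
  are regular. But $H$ also contains $v$, which is unipotent, non-trivial
  and not regular. So $H=\G$, and $\Gamma$ is thin.

  Finally, the triple $(\theta,v,n^{-1})$ defines a $\G$-local system on
  $\Pp^1-\{0,1,\infty\}$ with monodromy group $\Gamma$. It is irreducible,
  and its local monodromies are quasi-unipotent. The first cohomology of
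  the middle extension of its adjoint local system has dimension
  $$
  \dim\G-\dim Z(\theta)-\dim Z(v)-\dim Z(n)=133-63-63-7=0,
  $$
  so it is cohomologically rigid. F{\ae}rgeman~\cite{faergeman} has shown
  that, for a connected semisimple group, every local system on a curve
  with these three properties is of geometric origin.
\end{proof}

\section*{Appendix A: the conjugacy class of $v$}

We identify the class of $v$ in types $\Ee_7$ and $\Ee_8$, working in the
simply connected group over $\Cc$. For the dimensions of unipotent classes
we refer to~\cite[\S 13.1]{carter}.

Let $v=v'v''$ be the Jordan decomposition, with $v'$ semisimple. The
centralizer $L$ of $v'$ is connected reductive of maximal rank. Since
$\dim Z(v)=N$, the class of $v''$ in $L$ has dimension $\dim L-N$. Suppose
that $v'$ is not central. Then $\dim L\geq N$ leaves only the following
possibilities.
\begin{center}
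\begin{tabular}{c|cccc|ccc}
 & \multicolumn{4}{c|}{$\Ee_7$, $N=63$} &
 \multicolumn{3}{c}{$\Ee_8$, $N=120$}\\
\hline
type of $L$ & $E_6T_1$ & $D_6A_1$ & $D_6T_1$ & $A_7$ &
 $E_7A_1$ & $E_7T_1$ & $D_8$\\
$\dim L-N$ & $16$ & $6$ & $4$ & $0$ & $16$ & $14$ & $0$
\end{tabular}
\end{center}

A non-trivial unipotent class has dimension $2$ in $A_1$, and dimension at
least $18$, $22$ and $34$ in $D_6$, $E_6$ and $E_7$ respectively. So $L$
is of type $A_7$ or $D_8$, we have $v''=1$, and $v^2$ is central. This is
impossible, because $v^2=(\theta n\theta^{-1})\,\theta^2\,n$ lies in the
big cell, with component $n\neq1$ in $\U$.

Hence $v'$ is central. For $\Ee_8$ this means that $v$ is unipotent, and
then so is its reduction modulo any prime. For $\Ee_7$, we have $v'=\pm1$
on the representation of dimension $56$. Every $u_\alpha$ fixes the row
vector $(1,\ldots,1)$, so the sign is $+$, and $v$ is again unipotent.

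In both groups, the only unipotent class with centralizer of dimension $N$
is the class $4A_1$. In type $\Ee_7$, its Jordan blocks in dimension $56$
have sizes $4,3^6,2^{14},1^6$ (see~\cite{lawther}). So $X=\log v$
satisfies $X^4=0$, and $X^3$ has rank one.

\section*{Appendix B: table of matrix entries}

For reference, here are the possible entries of $\theta^{-1}v^k$ in type
$\Ee_7$, as found in the proof of Proposition~\ref{pr-entries}.
\begin{center}
\begin{tabular}{c|l}
$d(\lambda,\mu)$ & \emph{Entry in position} $(\lambda,\mu)$\\
\hline
$0$ & $k^3$\\
$1$ & $k^2(k\pm1)$\\
$2$ & $k(k\pm1)^2$ \ or \ $k(k^2-1)$\\
$3$ & $(k\pm1)^3$ \ or \ $(k^2-1)(k\pm1)$
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{bmr} M. Bate, B. Martin and G. R\"ohrle, \emph{A geometric
  approach to complete reducibility}, Invent. Math. 161 (2005).

\bibitem{belyi} G. V. Belyi, \emph{On Galois extensions of a maximal
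  cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem{bh} F. Beukers and G. Heckman, \emph{Monodromy for the
  hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{borel} A. Borel, \emph{Linear algebraic groups}, 2nd edition,
  Springer, 1991.

\bibitem{bt} C. Brav and H. Thomas, \emph{Thin monodromy in $Sp(4)$},
  Compos. Math. 150 (2014).

\bibitem{bs} E. Brieskorn and K. Saito, \emph{Artin-Gruppen und
  Coxeter-Gruppen}, Invent. Math. 17 (1972).

\bibitem{carter} R. W. Carter, \emph{Finite groups of Lie type}, Wiley,
  1985.

\bibitem{faergeman} J. F{\ae}rgeman, \emph{Motivic realization of rigid
  $G$-local systems on curves and tamely ramified geometric Langlands},
  arXiv:2405.18268.

\bibitem{fms} E. Fuchs, C. Meiri and P. Sarnak, \emph{Hyperbolic monodromy
  groups for the hypergeometric equation and Cartan involutions}, J. Eur.
  Math. Soc. 16 (2014).

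\bibitem{geck} M. Geck, \emph{Minuscule weights and Chevalley groups},
  Contemp. Math. 694 (2017).

\bibitem{gly} R. Guralnick, F. L\"ubeck and J. Yu, \emph{Rational rigidity
  for $F_4(p)$}, Adv. Math. 302 (2016).

\bibitem{gm} R. Guralnick and G. Malle, \emph{Rational rigidity for
  $E_8(p)$}, Compos. Math. 150 (2014).

\bibitem{hl} X. He and G. Lusztig, \emph{A generalization of Steinberg's
  cross-section}, J. Amer. Math. Soc. 25 (2012).

\bibitem{jkz} F. Jouve, E. Kowalski and D. Zywina, \emph{An explicit
  integral polynomial whose splitting field has Galois group $W(E_8)$},
  J. Th\'eor. Nombres Bordeaux 20 (2008).

\bibitem{jkz2} F. Jouve, E. Kowalski and D. Zywina, \emph{Splitting fields
  of characteristic polynomials of random elements in arithmetic groups},
  Israel J. Math. 193 (2013).

\bibitem{kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of
  Math. 108 (1978).

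\bibitem{lp} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic
  groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem{lawther} R. Lawther, \emph{Jordan block sizes of unipotent
  elements in exceptional algebraic groups}, Comm. Algebra 23 (1995).

\bibitem{ls} M. Liebeck and G. Seitz, \emph{Unipotent and nilpotent
  classes in simple algebraic groups and Lie algebras}, Amer. Math. Soc.,
  2012.

\bibitem{lusztig1} G. Lusztig, \emph{Elliptic elements in a Weyl group: a
  homogeneity property}, Represent. Theory 16 (2012).

\bibitem{lusztig2} G. Lusztig, \emph{On conjugacy classes in the Lie group
  $E_8$}, arXiv:1309.1382.

\bibitem{malle} G. Malle, \emph{Exceptional groups of Lie type as Galois
  groups}, J. reine angew. Math. 392 (1988).

\bibitem{sarnak} P. Sarnak, \emph{Notes on thin matrix groups}, in Thin
  groups and superstrong approximation, MSRI Publ. 61, 2014.

\bibitem{serre} J.-P. Serre, \emph{Topics in Galois theory}, Jones and
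  Bartlett, 1992.

\bibitem{springer} T. A. Springer, \emph{Linear algebraic groups}, 2nd
  edition, Birkh\"auser, 1998.

\bibitem{steinberg} R. Steinberg, \emph{Regular elements of semisimple
  algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem{tz} D. Testerman and A. Zalesski, \emph{Irreducibility in
  algebraic groups and regular unipotent elements}, Proc. Amer. Math. Soc.
  141 (2013).

\bibitem{yun} Z. Yun, \emph{Motives with exceptional Galois groups and the
  inverse Galois problem}, Invent. Math. 196 (2014).

\end{thebibliography}

\end{document}
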